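\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Prym}{\mathrm{Prym}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Res}{\operatorname{Res}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\begin{document}
\title[Teichm\"uller curves in Prym loci]{Teichm\"uller curves in three-dimensional Prym eigenform loci}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

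Let $X$ be a compact Riemann surface of genus $g$ with a holomorphic involution $\tau$ such that $X/\tau$ has genus $g-2$. Then $2\leq g\leq 5$, and $\tau$ has $10-2g$ fixed points. If $\omega\neq 0$ is a holomorphic $1$-form with $\tau^*\omega=-\omega$, the pair $(X,\omega)$ is called a \emph{Prym form}. It is a \emph{Prym eigenform} if $\omega$ is an eigenform for real multiplication on the Prym variety. McMullen~\cite{Mc2} proved that the eigenforms of a given discriminant form a closed $\GL^+(2,\R)$-invariant locus in each stratum. This locus has dimension $2+k$, where $k$ is the number of pairs of zeros exchanged by $\tau$.

A form with closed orbit is a \emph{Veech surface}, and its orbit projects to a \emph{Teichm\"uller curve}. The surface and the curve are \emph{non-arithmetic} if the form is not pulled back from a torus, and \emph{primitive} if it is not pulled back from any lower genus. For $k=0$ every Prym eigenform is a Veech surface. For $k=1$, the primitive Teichm\"uller curves are known in genus two and three. In genus two the only one comes from the regular decagon~\cite{Mc3}. In genus three there are none, by the computer-assisted work of Lanneau--M\"oller~\cite{LM} and Boulanger--Freedman~\cite{BF}. In genus four and five their number is finite for each discriminant, by a non-effective argument~\cite{LNW}, and their classification is stated as an open question in~\cite[\S 2.2]{LM}. We answer this question for all loci with $k=1$. Loci with $k\geq 2$ are not treated here.

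In genus four and five, the Prym forms with $k=1$ are the orientation covers of five strata of quadratic differentials:
$$
\begin{array}{ll}
\Prym(4,4)\simeq\Qc(8), & \Prym(3,3)\simeq\Qc(6,-1,-1),\\
\Prym(2,2,2)\simeq\Qc(4,1,-1),\quad & \Prym(4,1,1)\simeq\Qc(3,2,-1),
\end{array}
$$
and $\Qc(2,1,1)$, which reduces at once to genus two. We denote the exchanged zeros by $z$ and $\tau z$.

Eskin, McMullen, Mukamel and Wright~\cite{EMMW} showed that the forms $dx/y$ on the curves $y^6=(x-b_1)^5(x-b_2)^5(x-b_3)^4$, which are the cyclic forms of type $(1,1,2,8)$, generate a four-dimensional orbit closure containing infinitely many primitive Teichm\"uller curves. This is the \emph{arabesque locus} $\Ac$. The involution $y\mapsto -y$ shows that $\Ac\subset\Prym(3,3)$.

\begin{Theorem}\label{thm:main}
Let $(X,\omega)$ be a Prym form of genus four or five whose involution exchanges exactly one pair of zeros. If $(X,\omega)$ is a non-arithmetic Veech surface, then one of the following holds:
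\begin{enumerate}
\item it belongs to the arabesque locus;
\item it belongs to $\Prym(3,3)$ and is a double cover of a surface in the orbit of the regular decagon;
\item it belongs to $\Prym(4,4)$ and is an unramified double cover of a Prym eigenform in $\Hc(4)$.
\end{enumerate}
In particular, $\Prym(4,4)$, $\Prym(2,2,2)$ and $\Prym(4,1,1)$ contain no primitive Teichm\"uller curve.
\end{Theorem}

Together with~\cite{Mc3,LM,BF}, this gives

\begin{Corollary}
A primitive Teichm\"uller curve in a three-dimensional Prym eigenform locus is generated by the regular decagon or by a surface in the arabesque locus.
\end{Corollary}

We also obtain the orbit closures of rank two.

\begin{Theorem}\label{thm:rank2}
An orbit closure of rank two in $\Prym(4,4)$, $\Prym(3,3)$, $\Prym(2,2,2)$ or $\Prym(4,1,1)$ is a component of that locus, or the arabesque locus, or a four-dimensional locus of unramified double covers of Prym forms in $\Hc(4)$. Moreover, $\Ac$ is equal to
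$$
\Tc:=\{(X,\omega)\in\Prym(3,3),\ 3z \text{ is linearly equivalent to } 3\tau z\}.
$$
\end{Theorem}

\subsection*{Outline}
As in~\cite{Mc3,LM}, we apply M\"oller's torsion condition at a cusp. Those papers use irreducible cusps, where the condition becomes an equation in roots of unity. We use cusps at which $z$ and $\tau z$ lie on different components. No computer calculation is needed.

\begin{enumerate}
\item Such a cusp always exists (Lemma~\ref{lm:sep}), and it belongs to one of seven models (Proposition~\ref{prop:models}).

\item The periods of the Galois conjugate form give a multiplicative relation between explicit elements of the trace field (Proposition~\ref{prop:cusp}). This is a version for relative periods of the cross-ratio equations of~\cite{BM,BHM}.

\item Comparing valuations in this relation, and in one case looking at the next term of the expansion at the cusp, we exclude four models (Section~\ref{sec:exclude}). A fifth model gives only covers of the decagon (Section~\ref{sec:III}).

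\item In the last two models the relation only says that two moduli are equal. There we apply the residue theorem to a root of the function provided by the torsion condition. This leads to $\Tc$ and to the covers in case (3) (Section~\ref{sec:II:IV}). One exceptional cusp is treated in Appendix~\ref{sec:except}.

\item Theorem~\ref{thm:rank2} follows because Veech surfaces are dense in every four-dimensional orbit closure (Section~\ref{sec:proofs}).
\end{enumerate}

\section{Separating directions and their models}

Until Section~\ref{sec:proofs}, $(X,\omega)$ is a non-arithmetic Veech surface in one of the four loci of Theorem~\ref{thm:rank2}, and $\Sigma$ is its set of zeros.

\subsection{The torsion condition}
The relative periods of $\omega$ span the same $\Q$-vector space as the absolute ones, and this space has dimension two over the trace field $K$~\cite{GJ,KS}. As the anti-invariant part $H_1(X,\Q)^-$ has dimension four, $K$ is a real quadratic field. We write $x^\sigma$ for the conjugate of $x\in K$ and $N(x)=xx^\sigma$.

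Acting by $\GL^+(2,\R)$, we may assume that $u=[\re\omega]$ and $v=[\im\omega]$ lie in $H^1(X,\Sigma;K)$. For $t$ in the upper half-plane, let $(X_t,\omega_t)$ be the surface in the orbit with $\omega_t=\re\omega+t\im\omega$. We will use the following results of McMullen and M\"oller.

\begin{Theorem}[\cite{Mc1,Mo1,Mo2}]\label{thm:moller}\hfill
\begin{enumerate}
\item The absolute classes of $u,v,u^\sigma,v^\sigma$ form a basis of $H^1(X,\R)^-$. The planes $\langle u,v\rangle$ and $\langle u^\sigma,v^\sigma\rangle$ are orthogonal for the intersection form.
\item For every $t$ there are $\varphi(t)\in\C$ and a holomorphic form $\omega^\sigma_t$ on $X_t$ with absolute class $u^\sigma+\varphi(t)v^\sigma$.
\item For every $t$, the divisor $z-\tau z$ has finite order in $\Jac(X_t)/\Jac(X_t/\tau)$.
\end{enumerate}
\end{Theorem}

\begin{Corollary}\label{cor:torsion}
We have $[\omega_t^\sigma]=u^\sigma+\varphi(t)v^\sigma$ in $H^1(X,\Sigma;\C)$. There is an integer $M\geq1$ such that $M(z-\tau z)$ is principal on $X_t$ for every $t$.
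\end{Corollary}

\begin{proof}
Let $\gamma$ be a path from $\tau z$ to $z$. By (1), the map $(u,v):H_1(X,\Q)^-\to K^2$ is bijective. Hence there is a unique class $\delta\in\gamma-\tau_*\gamma+H_1(X,\Q)^-$ with $u(\delta)=v(\delta)=0$. By (3), for each $t$ this coset contains a class on which $\omega_t$ and $\omega^\sigma_t$ vanish. Since $t\notin\R$, that class is $\delta$. Now $u^\sigma$ and $v^\sigma$ also vanish on $\delta$, and $H_1(X,\Sigma;\Q)^-$ is spanned by $\delta$ and the absolute classes. This proves the first assertion. Invariant forms vanish on $\delta$ as well, so the second assertion follows from Abel's theorem.
\end{proof}

\subsection{Separating directions}
Consider a periodic direction. Acting by $\GL^+(2,K)$, we can make it horizontal, and make the modulus $\mu$ (height divided by circumference $w$) of each cylinder a positive integer. The orthogonality of $u^\sigma$ and $v$ reads
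\begin{equation}\label{eq:flux}
\sum_{\text{cylinders}}\mu\, N(w)=0 .
\end{equation}
So the norms of the circumferences do not all have the same sign. In particular, the circumferences span $K$ over $\Q$.

Cut $X$ along the core curves, and replace each half-cylinder by a half-infinite one. We obtain compact Riemann surfaces with punctures, which we call the \emph{components}. Each of them contains a zero of $\omega$. A cylinder gives two punctures $p$ and $p^*$. The form $\omega$ has a simple pole at $p$, with period $\rho_p=\pm w$ around it, and
$$
\rho_{p^*}=\rho_{\tau p}=-\rho_p .
$$
Identifying every $p$ with $p^*$ yields the stable curve over the corresponding cusp~\cite{Ma}. We say that the direction is \emph{separating} if $z$ and $\tau z$ lie on different components.

\begin{Lemma}\label{lm:sep}
The surface $(X,\omega)$ has a separating direction.
\end{Lemma}

\begin{proof}
Pass to a finite cover of the Teichm\"uller curve which carries a family with stable reduction at the cusps, and over which $z$ and $\tau z$ define sections. On the minimal regular model of the completed family, these extend to disjoint sections $S$ and $S'$. The family is not isotrivial, so every section has negative self-intersection~\cite{Ar}. Thus $(S-S')^2<0$.

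By Corollary~\ref{cor:torsion}, $M(S-S')$ is linearly equivalent to a divisor $V$ supported on fibers. If no direction is separating, then $S$ and $S'$ meet the same component of every fiber. This gives $M(S-S')^2=(S-S')\cdot V=0$, a contradiction.
\end{proof}

\subsection{The seven models}
From now on the horizontal direction is separating. Let $R$ be the component containing $z$. The other components are $\tau R$ and, if there is a third zero, an invariant component $R_1$. Each component contains exactly one zero.

\begin{Proposition}\label{prop:models}
All components are spheres, and the cylinders form three $\tau$-orbits. The periods $\rho_p$ are given by one of the following models, where $(a,b)$ is a $\Q$-basis of $K$.
$$
\begin{array}{|c|c|l|l|}
\hline
\text{Model} & \text{Locus} & \text{Periods on } R & \text{Periods on } R_1\\
\hline
\mathrm{I} & \Prym(4,4) & a,a,b,b,c,c\quad (c=-a-b) & \\
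\mathrm{II} & \Prym(4,4) & a,a,-a,-a,b,-b & \\
\mathrm{III} & \Prym(3,3) & a,a,b,b,c\quad (c=-2a-2b) & \\
\mathrm{IV} & \Prym(3,3) & a,a,-2a,b,-b & \\
\mathrm{V} & \Prym(2,2,2) & a,b,c,c\quad (2c=-a-b) & \pm a,\pm b\\
\mathrm{VI} & \Prym(4,1,1) & a,b,c\quad (c=-a-b) & \pm a,\pm b,\pm c\\
\mathrm{VII} & \Prym(4,1,1) & b/2,\,b/2,\,-b & \pm a,\pm a,\pm b\\
\hline
\end{array}
$$
Two equal periods on $R$ come from two exchanged cylinders joining $R$ to $\tau R$. The pair $b,-b$ on $R$ comes from a cylinder joining $R$ to itself. Each remaining period on $R$ comes from an invariant cylinder in Models {\rm III} and {\rm IV}, and from a cylinder joining $R$ to $R_1$ otherwise.
\end{Proposition}

\begin{proof}
The contribution of an orbit of cylinders to the list of periods on $R$ is
\begin{itemize}
\item $(\rho,\rho)$ for two exchanged cylinders joining $R$ to $\tau R$;
\item $(\rho,-\rho)$ if one of the cylinders joins $R$ to itself;
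\item $(\rho)$ for an invariant cylinder joining $R$ to $\tau R$, or if one of the cylinders joins $R$ to $R_1$.
\end{itemize}
Since $X$ is connected, the residue theorem on $R$ is a non-trivial rational relation between the circumferences of the orbits. These span $K$, so there are at least three orbits.

A component of genus $h$ with a zero of order $m$ has $m+2-2h$ punctures. Hence there are at most five cylinders in $\Prym(3,3)$ and at most six in the other loci, with equality only if all components are spheres. An invariant cylinder contains two regular fixed points of $\tau$. So there is at most one in $\Prym(3,3)$, and none in the other loci. This proves the first assertion, and shows that an invariant cylinder is present in $\Prym(3,3)$.

If there are two zeros, the residue theorem allows at most one orbit of type $(\rho,-\rho)$. This gives Models I--IV.

In $\Prym(2,2,2)$, choose a coordinate $s$ on $R_1$ with the zero at $\infty$ and $\tau(s)=-s$. The punctures $\pm s_1,\pm s_2$ have periods $\pm\rho_1,\pm\rho_2$, and the vanishing of $\omega$ at $\infty$ gives $\rho_1s_1+\rho_2s_2=0$. Thus $|\rho_1|\neq|\rho_2|$, and no cylinder joins $R_1$ to itself. So $R$ has two punctures leading to $R_1$, and the sum of their periods is not zero. This gives Model V.

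In $\Prym(4,1,1)$, the sphere $R$ has three punctures, so the type $(\rho,-\rho)$ is impossible. This leaves Models VI and VII.
\end{proof}

We set $r=b/a$. On each component we use a coordinate $s$ with the zero at $\infty$. On $\tau R$ we take $s\circ\tau$, and on $R_1$ we require $\tau(s)=-s$. If the punctures are at $s=s_p$ and the zero has order $m$, then
\begin{equation}\label{eq:moments}
\omega=\frac1{2\pi i}\sum_p\frac{\rho_p\,ds}{s-s_p},\qquad \sum_p\rho_ps_p^{\,l}=0\quad (0\leq l\leq m).
\end{equation}

\section{Equations at a cusp}

\subsection{Plumbing}
We index the three orbits of cylinders by $j$. For each puncture $p$, choose a singular point on the boundary of its half-cylinder, compatibly with $\tau$. Integrating from this point, we get a coordinate $x_p=\exp(2\pi i\int\omega/\rho_p)$ which maps the half-cylinder onto the punctured unit disc.

For small $q=(q_1,q_2,q_3)$, let $Y_q$ be the curve obtained by the gluings $x_px_{p^*}=q_p$, where $q_p=q_j$ if $p$ comes from the orbit $j$. Both $\omega$ and $\tau$ are defined on $Y_q$. Let $\gamma_j$ be a saddle connection crossing a cylinder of the orbit $j$ upwards, between the chosen singular points. Then
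$$
X_t=Y_{q(t)},\qquad q_j(t)=e^{2\pi i(\zeta_j+\mu_jt)},\qquad \zeta_j=u(\gamma_j)/w_j\in K.
$$
The next lemma is a simple case of the classical variational formulas~\cite{Ya,HN}. Such formulas were applied to Teichm\"uller curves in~\cite{AN}.

\begin{Lemma}\label{lm:var}
Let $(\pi_p)$ be complex numbers with $\pi_{p^*}=-\pi_p$. For small $q$ there is a unique stable form $\eta_q$ on $Y_q$, with at most simple poles on $\Sigma$, whose period around each $p$ is $\pi_p$. It depends holomorphically on $q$. In the cylinder of $p$ we have
\begin{equation}\label{eq:neck}
\eta_q=(\pi_p/\rho_p)\,\omega+dA(x_p,q)+dB(x_{p^*},q),
\end{equation}
with $A,B$ holomorphic and $A(0,q)=B(0,q)=0$. On compact subsets of a punctured component,
\begin{equation}\label{eq:var}
\eta_q=\eta_0+\sum_p q_p\,\frac{e(p^*)}{k_pk_{p^*}}\;d\Big(\frac1{s-s_p}\Big)+O(|q|^2).
\end{equation}
Here the sum is over the punctures of the component, $k_p=(dx_p/ds)(p)\neq0$, and $e(p)$ is the value at $p$ of $(\eta_0-(\pi_p/\rho_p)\omega)/ds$.
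\end{Lemma}

\begin{proof}
The spaces of stable forms with at most simple poles on $\Sigma$ have constant dimension, so they form a holomorphic vector bundle. The map to the periods $(\pi_p)$ is an isomorphism at $q=0$, because each component is a sphere containing one point of $\Sigma$. It remains an isomorphism nearby.

Near a node, $\eta_q$ is $dx_p/x_p$ times a holomorphic function on the total space. Expanding this function and using $x_px_{p^*}=q_p$ gives~\eqref{eq:neck}. Substitute $x_{p^*}=q_p/x_p$ and differentiate with respect to $q_j$ at $q=0$. The resulting form on the component has no residues, and is holomorphic except at the punctures of the orbit $j$. At such a puncture its principal part is that of $d\big(e(p^*)/(k_{p^*}x_p)\big)$. On a sphere, this determines the form and proves~\eqref{eq:var}.
\end{proof}

If $\pi_{\tau p}=-\pi_p$ for all $p$, then $\eta_q$ is anti-invariant by uniqueness, and $e(\tau p)=-e(p)$. We always have $k_{\tau p}=k_p$.

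\subsection{The conjugate form}
Let $\eta^\sigma_q$ be the family with periods $\rho_p^\sigma$. It has no poles on $\Sigma$, and $\eta^\sigma_{q(t)}=\omega^\sigma_t$. Define
$$
F_j(q)=\int_{\gamma_j}\Big(\frac{\eta^\sigma_q}{w_j^\sigma}-\frac{\omega}{w_j}\Big).
$$
By~\eqref{eq:neck}, $F_j$ is holomorphic near $q=0$. If $p,p^*$ are the punctures of the cylinder containing $\gamma_j$, then
\begin{equation}\label{eq:F}
F_j(q)=\sum_{n\in\{p,p^*\}}\int_\infty^{n}\Big(\frac{\eta^\sigma_q}{\rho_n^\sigma}-\frac{\omega}{\rho_n}\Big)\qquad\text{when } q_j=0.
\end{equation}
For $x,y\in K$ put $x\wedge y=(xy^\sigma-x^\sigma y)/(ab^\sigma-a^\sigma b)$. This is the alternating $\Q$-bilinear form with $a\wedge b=1$. Set
$$
E(p)=\sum_{n\neq p}(\rho_p\wedge\rho_n)\log|s_p-s_n|,\qquad D_j=E(p)+E(p^*),
$$
where $n$ runs over the other punctures of the component of $p$. Note that $E(\tau p)=E(p)$.

\begin{Proposition}\label{prop:cusp}\hfill
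\begin{enumerate}
\item There is $C\in\R$ such that $D_j=C\mu_jN(w_j)$ for $j=1,2,3$.
\item The quantity $\big(F_j(q(t))-F_j(0)\big)/\mu_j$ does not depend on $j$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We have $u(\gamma_j)=\zeta_jw_j$ and $v(\gamma_j)=\mu_jw_j$, with $\mu_j$ rational. Corollary~\ref{cor:torsion} gives
$$
F_j(q(t))=\zeta_j^\sigma-\zeta_j+\mu_j(\varphi(t)-t).
$$
Letting $\im t\to\infty$, we obtain (2), and we see that $\im F_j(0)/\mu_j$ does not depend on $j$. By~\eqref{eq:moments} and~\eqref{eq:F},
$$
\im F_j(0)=-\frac{ab^\sigma-a^\sigma b}{2\pi}\cdot\frac{D_j}{N(w_j)},
$$
and (1) follows.
\end{proof}

\subsection{Valuations}
In what follows, $\nu$ denotes the integer-valued valuation at a prime ideal of $K$.

\begin{Lemma}\label{lm:val}
Suppose that $D_1,D_2,D_3$ are obtained by multiplying $\log|P_2/P_3|$, $\log|P_3/P_1|$, $\log|P_1/P_2|$ by non-zero rational numbers, where $P_1,P_2,P_3\in K^*$. Let $\nu$ be a valuation for which the $\nu(P_j)$ are not all equal. Then they are pairwise distinct. If moreover $\nu(P_1P_2)=\nu(P_3^2)$, then $|P_1P_2|=P_3^2$.
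\end{Lemma}

\begin{proof}
By Proposition~\ref{prop:cusp}, the three logarithms equal $C'n_1,C'n_2,C'n_3$ with $C'\in\R$ and non-zero integers $n_j$. Hence $(P_2/P_3)^{n_2}=\pm(P_3/P_1)^{n_1}$, and similarly for the other pairs. So the vector $\big(\nu(P_2/P_3),\nu(P_3/P_1),\nu(P_1/P_2)\big)$ is a non-zero multiple of $(n_1,n_2,n_3)$, and none of its entries vanishes. If the first two entries agree, then $n_1=n_2$ and $|P_2/P_3|=|P_3/P_1|$.
\end{proof}

\section{Excluding Models I, V, VI and VII}\label{sec:exclude}

When the three orbits have circumferences $|a|,|b|,|c|$, we index them by $a,b,c$.

\subsection{Models I and VI}

\begin{Lemma}\label{lm:I:VI}
In Models {\rm I} and {\rm VI} we have $D_a=\log|P_c/P_b|$, and cyclically, where
$$
P_a=\frac{a^2}{b-c},\qquad P_b=\frac{b^2}{c-a},\qquad P_c=\frac{c^2}{a-b}.
$$
\end{Lemma}

\begin{proof}
In both models $a\wedge b=b\wedge c=c\wedge a=1$.

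\noindent\textbf{Model I.} Let $U_a,U_b,U_c$ be the monic quadratic polynomials vanishing at the punctures of period $a,b,c$. If they were linearly dependent, $\omega$ would be the pull-back by $U_a/U_c$ of a form with three simple poles and one simple zero. It could then not have a zero of order four. So $[U_a:U_b:U_c]$ embeds $R$ as a conic.

By~\eqref{eq:moments}, $a\log(U_a/U_c)+b\log(U_b/U_c)=O(s^{-5})$. Hence there is a local coordinate $\xi$ at $\infty$ with $U_a/U_c=e^{b\xi}$ and $U_b/U_c=e^{-a\xi}+O(\xi^5)$. The equation of the conic becomes $\sum c_\lambda e^{\lambda\xi}=O(\xi^5)$, where $\lambda$ runs over the six distinct numbers $2b,-2a,0,b-a,b,-a$. By the Vandermonde formula, $c_\lambda$ is proportional to $\prod_{\lambda'\neq\lambda}(\lambda-\lambda')^{-1}$. For $\lambda=2b,-2a,0$, the products $\prod(\lambda-\lambda')$ are
$$
4b^2c^2(b-c),\qquad 4a^2c^2(c-a),\qquad 4a^2b^2(a-b).
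$$
So the coefficients of $U_a^2,U_b^2,U_c^2$ are proportional to $P_a,P_b,P_c$. The product of the values of $U_b/U_c$ at the two roots of $U_a$ is therefore $P_c/P_b$. By definition, $D_a$ is the logarithm of its absolute value.

\noindent\textbf{Model VI.} Let $s_a,s_b,s_c$ be the punctures of period $a,b,c$ on the component under consideration. On $R$, equation~\eqref{eq:moments} gives $b(s_b-s_a)+c(s_c-s_a)=0$. So $R$ contributes $\log|c/b|$ to $D_a$.

On $R_1$, the vector $(a,b,c)$ is orthogonal to $(s_a^l,s_b^l,s_c^l)$ for $l=0,1,3$. The determinant of these three vectors is a Vandermonde determinant times $s_a+s_b+s_c$, so this sum vanishes. After scaling, $(s_a,s_b,s_c)=(b-c,c-a,a-b)$. The contribution of $R_1$ is
$$
\log\Big|\frac{s_a-s_b}{s_a+s_b}\Big|-\log\Big|\frac{s_a-s_c}{s_a+s_c}\Big|=\log\Big|\frac{c(c-a)}{b(a-b)}\Big|.
$$
Adding the two contributions gives the formula.
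\end{proof}

\begin{Proposition}\label{prop:I:VI}
Models {\rm I} and {\rm VI} do not occur.
\end{Proposition}

\begin{proof}
Fix $\nu$, and scale $(a,b,c)$ so that the least of their valuations is $0$. If all three are $0$, then two of the $\nu(P_j)$ agree, because $b-c$, $c-a$, $a-b$ sum to zero. Otherwise exactly one is positive, say $\nu(a)$, and $\nu(P_b)=\nu(P_c)=0$. In both cases all the $\nu(P_j)$ agree, by Lemma~\ref{lm:val}. In the second case we get $2\nu(a)=\nu(a+2b)$, which forces $\nu(a)=\nu(2)$.

Thus the ratios of the $P_j$ are units. Moreover, if $\mathfrak a$ is the fractional ideal generated by $a$ and $b$, then $a\mathfrak a^{-1},b\mathfrak a^{-1},c\mathfrak a^{-1}$ are pairwise coprime divisors of $2$. Let $n_a,n_b,n_c$ be the norms of $a,b,c$ divided by that of $\mathfrak a$. These are integers whose product divides $4$. Since $N(b-c)=2N(b)+2N(c)-N(a)$, we have
$$
\frac{|2n_b+2n_c-n_a|}{n_a^2}=\frac{|2n_c+2n_a-n_b|}{n_b^2}=\frac{|2n_a+2n_b-n_c|}{n_c^2}.
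$$
Two of the integers have the same absolute value, say $|n_a|=|n_b|$. If $n_b=-n_a$, the first equality reads $|2n_c-3n_a|=|2n_c+3n_a|$, which is impossible. So $n_a=n_b$, and $n_c$ has the opposite sign by~\eqref{eq:flux}. Up to a common sign, $(n_a,n_c)$ is $(1,-1)$, $(1,-2)$, $(1,-4)$ or $(2,-1)$. The first fraction is then $1,3,7,0$ respectively, while the last is $5,\frac32,\frac12,9$. This is a contradiction.
\end{proof}

\subsection{Model V}

\begin{Proposition}\label{prop:V}
Model {\rm V} does not occur.
\end{Proposition}

\begin{proof}
\underline{Step 1: the moduli.} Center the coordinate on $R$ at the midpoint of the two punctures of period $c$. By~\eqref{eq:moments}, after scaling, the punctures of period $a$ and $b$ are $s=b$ and $s=-a$, and those of period $c$ are $p_\pm=\pm\sqrt{ab}$. On $R_1$ the punctures of period $\pm a$ and $\pm b$ are $\pm b$ and $\mp a$. Since $b\wedge c=c\wedge a=\frac12$, we find
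$$
D_a=\Big(\log|a+b|-\tfrac12\log|b^2-ab|\Big)+\log\Big|\frac{a+b}{a-b}\Big|.
$$
Computing $D_b$ and $D_c$ in the same way, we obtain
$$
2D_a=\log|P/b|,\quad 2D_b=\log|a/P|,\quad 2D_c=\log|b/a|,\qquad P=\frac{(a+b)^4}{(a-b)^3}.
$$
If $\nu(a)\neq\nu(b)$, then $\nu(P)$ is the smaller of the two, which contradicts Lemma~\ref{lm:val}. So $\nu(a)=\nu(b)=\nu(P)$ for all $\nu$. That is, $r$ is a unit and $4\nu(1+r)=3\nu(1-r)$. If these valuations were positive, the smaller one, $\nu(1+r)$, would equal $\nu(2)\leq 2$ and be divisible by $3$. Hence $1+r$ and $1-r$ are units.

From $N(1+r)+N(1-r)=2+2N(r)$ we deduce $N(r)=-1$, and then $r+r^\sigma=\pm1$. Up to exchanging $a$ and $b$, we have $r=\pm\phi$, where $\phi$ is the golden ratio. For $r=\phi$ we get $|P/a|=\phi^{11}$ and $N(a):N(b):N(c)=1:-1:\frac14$. For $r=-\phi$ we get $|P/a|=\phi^{-10}$ and $N(a):N(b):N(c)=1:-1:-\frac14$. By Proposition~\ref{prop:cusp}(1),
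$$
\mu_a:\mu_b:\mu_c=10:11:4\quad\text{or}\quad 11:10:4.
$$

\noindent\underline{Step 2: the next term.} In both cases $q_a(t)$ and $q_b(t)$ are $o(q_c(t))$. By Proposition~\ref{prop:cusp}(2),
\begin{equation}\label{eq:V}
\frac1{\mu_a}\frac{\partial F_a}{\partial q_c}(0)=\frac1{\mu_b}\frac{\partial F_b}{\partial q_c}(0).
\end{equation}
On $R$, the form $\eta_0^\sigma-(c^\sigma/c)\omega$ is a multiple of $ds/((s-b)(s+a))$, and it is not zero because $a/c$ is irrational. It follows that $e(p_+)=-e(p_-)\neq0$. As $p_\pm^*=\tau p_\mp$, formula~\eqref{eq:var} shows that $\partial\eta^\sigma_q/\partial q_c$ at $q=0$ is $\lambda\, d\big(1/(s^2-ab)\big)$ on $R$, with $\lambda\neq0$, and is zero on $R_1$. By~\eqref{eq:F},
$$
\frac{\partial F_a}{\partial q_c}(0)=\frac{\lambda}{a^\sigma b(b-a)},\qquad \frac{\partial F_b}{\partial q_c}(0)=\frac{\lambda}{b^\sigma a(a-b)}.
$$
So~\eqref{eq:V} gives $\mu_a/\mu_b=-r^\sigma/r=\phi^{-2}$, which is irrational. This is a contradiction.
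\end{proof}

\subsection{Model VII}
The following lemma also applies to Model II.

\begin{Lemma}\label{lm:sphere}
Consider a component with periods $a,a,-a,-a,b,-b$. Place the punctures of period $\pm b$ at $s=\pm1$. Then those of period $a$ and $-a$ are respectively the roots of
$$
U=s^2+rs+P\quad\text{and}\quad V=s^2-rs+P,\qquad\text{where } P=(r^2-1)/3 .
$$
Moreover $\log|U(1)/U(-1)|\neq0$.
\end{Lemma}

\begin{proof}
These polynomials satisfy~\eqref{eq:moments} with $m=4$. The equations with $l$ even hold by symmetry, and those with $l=1,3$ read $-2r+2r=0$ and $2(-r^3+3rP)+2r=0$. For any solution $(\tilde U,\tilde V)$ we have $\tilde U/\tilde V-U/V=O(s^{-5})$. So the polynomial $\tilde UV-U\tilde V$ is zero, which gives uniqueness. Finally $3U(\pm1)=r^2+2\pm3r$, and $r\neq0$.
\end{proof}

\begin{Proposition}\label{prop:VII}
Model {\rm VII} does not occur.
\end{Proposition}

\begin{proof}
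The periods on $R$ are commensurable, so $E(p)=0$ for all $p\in R$. The cylinders joining $R$ to $\tau R$ thus have $D_j=0$, and $C=0$ in Proposition~\ref{prop:cusp}. But the cylinders joining $R$ to $R_1$ have $D_j=\pm\log|U(1)/U(-1)|\neq0$.
\end{proof}

\section{Model III and the regular decagon}\label{sec:III}

\begin{Proposition}\label{prop:III}
In Model {\rm III}, $(X,\omega)$ is a double cover of a surface in the orbit of the regular decagon.
\end{Proposition}

\begin{proof}
Place the puncture of period $c$ at $0$. Let $U_a=s^2+u_1s+u_2$ and $U_b=s^2+v_1s+v_2$ vanish at the punctures of period $a$ and $b$. The equations~\eqref{eq:moments} are
$$
au_1+bv_1=a(u_1^2-2u_2)+b(v_1^2-2v_2)=a(u_1^3-3u_1u_2)+b(v_1^3-3v_1v_2)=0.
$$

\noindent\textbf{First case: $u_1=0$.} Then $v_1=0$, and $\iota(s)=-s$ preserves $\omega$ on $R$. Extend $\iota$ to $\tau R$ so that it commutes with $\tau$. We may choose the coordinates at the roots of $U_aU_b$ so that $x_{\iota p}\circ\iota=x_p$. At the two remaining punctures, $x_p\circ\iota=-x_p$. So $\iota$ respects all the gluings, and defines an involution of $X$ which preserves $\omega$ and fixes both zeros. The quotient is a non-arithmetic Veech surface in $\Hc(1,1)$. By~\cite{Mc3}, it lies in the orbit of the regular decagon.

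\medskip
\noindent\textbf{Second case: $u_1\neq0$.} We show that this is impossible. Scale $s$ so that $(u_1,v_1)=(b,-a)$. Then $u_2=b(a+2b)/6$ and $v_2=a(2a+b)/6$. The resultant of $U_a$ and $U_b$ is
$$
W=(u_2-v_2)^2+(u_1-v_1)(u_1v_2-u_2v_1)=(a+b)^2(a+2b)(2a+b)/18.
$$
We have $D_a=\log|W/u_2^2|$, $D_b=\log|v_2^2/W|$ and $D_c=2\log|u_2^2/v_2^2|$. So Lemma~\ref{lm:val} applies to
$$
P_1=b^2(a+2b)^2,\qquad P_2=a^2(2a+b)^2,\qquad P_3=2(a+b)^2(a+2b)(2a+b).
$$
The equality $|P_1P_2|=P_3^2$ would mean $ab=\pm2(a+b)^2$, which has no real solution with $b/a$ irrational.

Fix $\nu$. By symmetry and scaling, assume $\nu(b)=0$ and $\nu(a)=k\geq0$. Put $l=\nu(2)$. The triple $(\nu(P_1),\nu(P_2),\nu(P_3))$ is
\begin{itemize}
\item $(0,0,n)$ with $n>0$, if $\nu(a+b)>0$;
\item $(2k,2k,k+l)$, if $\nu(a+b)=0$ and $k<l$;
\item $(2l,2k,2l)$, if $k>l$.
\end{itemize}
Lemma~\ref{lm:val} excludes these cases. So $\nu(a+b)=0$ and $k=l$. Then $\nu(P_1P_2)=\nu(P_3^2)$, and the same lemma shows that all the $\nu(P_j)$ agree.

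Now scale so that $a+b=1$. We have shown that $a,b$ are algebraic integers, and that $ab/2$ and $P_1/P_2$ are units. The norms $n_a=N(a)$ and $n_b=N(b)$ therefore satisfy
$$
|n_an_b|=4,\qquad |n_b(2+2n_b-n_a)|=|n_a(2+2n_a-n_b)|\neq0.
$$
By~\eqref{eq:flux} they are not both positive. Up to symmetry, three cases remain. If $n_a=n_b=-2$, both sides vanish. If $(n_a,n_b)=(2,-2)$, they are $8$ and $16$. If $|n_a|=4$ and $|n_b|=1$, the left side is at most $8$ and the right side is at least $20$. Each case is a contradiction.
\end{proof}

\section{Models II and IV}\label{sec:II:IV}

Let the orbit $1$ be the one with periods $a,a$ on $R$, and the orbit $2$ the other one joining $R$ to $\tau R$. We call their punctures \emph{connecting}. The orbit $3$ gives the punctures $p_\pm\in R$ of period $\pm b$. Let $f_0$ be the monic polynomial whose roots are the connecting punctures of $R$. Its degree is $4$ in Model II and $3$ in Model IV, which is the order of $z$ in both cases. We write $\tilde\omega=2\pi i\,\omega/a$.

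\subsection{The limit}

\begin{Lemma}\label{lm:limit}
We have $\mu_1=\mu_2$ and $f_0(p_+)=f_0(p_-)$. The sum of the residues of $\tilde\omega/f_0$ at the punctures of the orbit $2$ on $R$ is not zero, except possibly in Model {\rm IV} with $r^2=3/2$.
\end{Lemma}

\begin{proof}
\textbf{Model II.} In the notation of Lemma~\ref{lm:sphere}, $D_1=D_2=\log|U(1)/U(-1)|\neq0$. So $\mu_1=\mu_2$ by Proposition~\ref{prop:cusp}. The polynomial $f_0=UV$ is even, so $f_0(1)=f_0(-1)$.

By the residue theorem, it is enough to prove the last assertion for the orbit $1$. For some constant $k\neq0$,
$$
\tilde\omega=\Big(\frac{U'}{U}-\frac{V'}{V}+\frac{2r}{s^2-1}\Big)ds=\frac{k\,ds}{(s^2-1)f_0}.
$$
At a root $p$ of $U$ we have $(p^2-1)f_0'(p)=k$ and $V(p)=-2rp$. Subtracting the exact form $df_0/f_0^2$, we get
$$
k\Res_p\frac{\tilde\omega}{f_0}=2r-2(p^2-1)\frac{V'(p)}{V(p)}=2r+\frac{2p^2-rp-2+r/p}{r}.
$$
Since $r^2=3P+1$, the sum over the two roots is
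$$
\frac{7r^2-4P-4-r^2/P}{r}=\frac{17P^2-1}{rP}.
$$
If it vanished, we would have $r^2=1\pm3/\sqrt{17}$ and $N(r)^2=8/17$. This is impossible, as $N(r)\in\Q$.

\medskip
\noindent\textbf{Model IV.} Place the puncture of period $-2a$ at $0$, and write $p_+=-\alpha$, $p_-=-\beta$. Scale $s$ so that $\beta-\alpha=1$, and define $y$ by $\alpha+\beta=r+y$. Let $f_0=sU$. The equations~\eqref{eq:moments} with $l=1,2$ and with $l=3$ give respectively
$$
U=s^2+rs-ry/2,\qquad 3y^2=r^2-1.
$$
In particular $y\neq0$, and
$$
U(-\alpha)=-y\beta,\qquad U(-\beta)=-y\alpha,\qquad \alpha\beta=y(2y+r)/2.
$$
Hence $f_0(p_\pm)=\alpha\beta y$, $D_1=\log|\beta/\alpha|$ and $D_2=4\log|\beta/\alpha|$. The equality $|\alpha|=|\beta|$ would mean $\re(r+y)=0$. This cannot happen, since $y$ is either purely imaginary or real with $|y|<|r|$. As $N(2a)=4N(a)$, we conclude that $\mu_1=\mu_2$.

Adding the exact form $2df_0/f_0^2$, we find
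$$
\Res_0\frac{\tilde\omega}{f_0}=\frac1{U(0)}\Big(\frac{3r}{U(0)}+\frac r{\alpha\beta}\Big).
$$
This vanishes only if $U(0)=-3\alpha\beta$, that is, $y=-r/3$. In that case $r^2=3/2$.
\end{proof}

\subsection{A root of the torsion function}
Let $\theta_q$ be the anti-invariant family of Lemma~\ref{lm:var} with period $2\pi i$ at the connecting punctures of $R$ and period $0$ at $p_\pm$. On $R$ we have $\theta_0=df_0/f_0$. The function $f=f_q=\exp\int\theta_q$ is single-valued on the complement in $R$ of small discs around the punctures. We normalize it by $(f/f_0)(\infty)=1$. It has no zeros, it has a pole of order $\deg f_0$ at $z$, and it extends from each puncture to the whole corresponding cylinder.

On the cylinder joining $p_+$ to $p_-$, the two extensions of $f$ differ by a constant factor $m(q)$. By~\eqref{eq:neck} and Lemma~\ref{lm:limit}, $m(q)\to1$ as $q\to0$. On a cylinder of the orbit $j\in\{1,2\}$, the product $f\cdot(f\circ\tau)$ is a constant, because $\theta_q$ is anti-invariant. This constant $\kappa_j(q)$ is the same for a cylinder and its image under $\tau$.

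\begin{Proposition}\label{prop:kappa}
If $q=q(t)$ with $\im t$ large enough, then $m(q)=1$ and $\kappa_1(q)=\kappa_2(q)$.
\end{Proposition}

\begin{proof}
\underline{Step 1: $m=1$.} Let $G_t$ be a function on $X_t$ with divisor $M(\tau z-z)$. Then $dG_t/G_t$ is the unique differential of the third kind with its residues and with purely imaginary periods. So it is anti-invariant and continuous in $t$. Its periods around the punctures are $2\pi in_p$, with integers $n_p$ independent of $t$. It therefore belongs to a fixed family as in Lemma~\ref{lm:var}. By anti-invariance, $n_p$ takes a single value $n_j$ on the connecting punctures of $R$ in the orbit $j$.

By~\eqref{eq:neck}, the variation of $\log|G_t|$ across the cylinder of $p$ is $-2\pi n_p\mu\im t+O(1)$, where $\mu$ is the modulus of that cylinder on $X$. Its variation along a fixed path in a component, avoiding zeros and punctures, is $O(1)$. Since $\log|G_t|$ is single-valued, we get $n_{p_\pm}=0$ and $n_1\mu_1=n_2\mu_2$. Hence $n_1=n_2$ and $dG_t/G_t=n_1\theta_{q(t)}$, with $n_1\neq0$. So $m(q(t))$ is a root of unity of bounded order. As it tends to $1$, it equals $1$ for $\im t$ large.

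\medskip
\noindent\underline{Step 2: the residue theorem.} Let $\ell_p$ be a positively oriented circle around $p$. For $j=1,2$, set
$$
I_j=\sum_p\int_{\ell_p}\frac{\omega}{f},\qquad J_j=\sum_p\int_{\ell_p}f\omega,
$$
where $p$ runs over the punctures of $R$ in the orbit $j$. Both $\omega/f$ and $f\omega$ are holomorphic on $R$ minus the discs, including at $z$. Since $m=1$, their integrals over $\ell_{p_+}$ and $\ell_{p_-}$ cancel. Therefore
$$
I_1+I_2=0,\qquad J_1+J_2=0.
$$
For a connecting puncture $p$, the circle $\ell_p$ is homotopic in its cylinder to $-\ell_{p^*}$. Using $\tau^*\omega=-\omega$, we obtain
$$
\int_{\ell_p}f\omega=-\kappa_j\int_{\ell_{p^*}}\frac{\omega}{f\circ\tau}=\kappa_j\int_{\ell_{\tau p^*}}\frac{\omega}{f}.
$$
Thus $J_j=\kappa_jI_j$, and $(\kappa_1-\kappa_2)I_2=0$.

As $\im t\to\infty$, $I_2$ tends to $a$ times the sum of residues in Lemma~\ref{lm:limit}. If this sum is not zero, then $I_2\neq0$ for $\im t$ large. If it is zero, the same conclusion is proved in Appendix~\ref{sec:except}. Hence $\kappa_1=\kappa_2$.
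\end{proof}

\begin{Corollary}\label{cor:IV}
In Model {\rm IV}, $(X,\omega)\in\Tc$.
\end{Corollary}

\begin{proof}
For $\im t$ large, the functions $f$ on $R$ and $\kappa_1/(f\circ\tau)$ on $\tau R$ glue to a meromorphic function on $X_t$ with divisor $3\tau z-3z$. The class of this divisor in $\Jac(X_t)$ depends holomorphically on $t$, so it vanishes for all $t$.
\end{proof}

\begin{Corollary}\label{cor:II}
In Model {\rm II}, $(X,\omega)$ is an unramified double cover of a Prym eigenform in $\Hc(4)$.
\end{Corollary}

\begin{proof}
The involution $\jmath(s)=-s$ of $R$ sends $\omega$ to $-\omega$, preserves $f_0$, and exchanges the punctures of the orbits $1$ and $2$. Extend it to $\tau R$ so that it commutes with $\tau$, and choose the coordinates so that $x_{\jmath p}\circ\jmath=x_p$. If $p,\tilde p$ are the punctures of $R$ in the orbit $j$, then~\eqref{eq:neck} gives
$$
\lim_{q\to0}\frac{\kappa_j(q)}{q_j}=\frac{df_0}{dx_p}(p)\cdot\frac{df_0}{dx_{\tilde p}}(\tilde p).
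$$
By symmetry, this non-zero limit is the same for $j=1,2$. So Proposition~\ref{prop:kappa} implies $q_1(t)/q_2(t)\to1$. This ratio is constant because $\mu_1=\mu_2$. Hence $q_1(t)=q_2(t)$, and $\jmath$ respects the gluings.

The involution $\jmath\tau$ of $X$ preserves $\omega$ and exchanges its zeros, so it has no fixed point. The quotient is a non-arithmetic Veech surface in $\Hc(4)$, to which $\tau$ descends. Its anti-invariant homology has dimension at most four, as on $X$, and at least four, because the periods have rank four. So the quotient is a Prym form, and it is an eigenform since it is a Veech surface.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

Lemma~\ref{lm:sep}, Propositions~\ref{prop:models}, \ref{prop:I:VI}, \ref{prop:V}, \ref{prop:VII}, \ref{prop:III} and Corollaries~\ref{cor:IV}, \ref{cor:II} prove

\begin{Proposition}\label{prop:summary}
For surfaces in the four loci of Theorem~\ref{thm:rank2}, Theorem~\ref{thm:main} holds with $\Tc$ in place of the arabesque locus.
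\end{Proposition}

The set $\Tc$ is closed. To compare it with $\Ac$, we need

\begin{Lemma}\label{lm:irred}
The set $\Tc$ is contained in an irreducible subvariety of $\Hc(3,3)$ of dimension at most four.
\end{Lemma}

\begin{proof}
Let $(X,\omega)\in\Tc$. Choose a function $h$ with divisor $3\tau z-3z$, normalized by $h\circ\tau=1/h$. Multiplication by $\omega$ identifies the anti-invariant functions with poles bounded by $3z+3\tau z$ with the invariant holomorphic forms. So these functions form a plane, which contains $h-1/h$. It also contains a function $y\neq0$ with poles of order at most two at $z$ and $\tau z$. The order is exactly two, since a trigonal curve of genus four is not hyperelliptic. Thus $y$ generates the function field over $\C(h)$.

The coefficient of $y^{3-l}$ in its minimal polynomial is a Laurent polynomial in $h$ with exponents between $-2l/3$ and $2l/3$. It is multiplied by $(-1)^l$ under $h\mapsto1/h$. After scaling $y$, we get an equation
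$$
Q:=y^3+\big(c_0+c_1(h+h^{-1})\big)y+c_2(h-h^{-1})+h^2-h^{-2}=0 .
$$
On the normalization of any such curve, the form $dh/(h\,\partial_yQ)$ has triple zeros at the two points over $h=0,\infty$, and no other zeros. It has poles exactly over the singular points of $\{Q=0\}\subset\C^*\times\C$. Since $X$ has genus four, its affine curve is smooth and $\omega$ is proportional to this form. So $\Tc$ lies in the image in $\Hc(3,3)$ of a Zariski open subset of $\C^3\times\C^*$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rank2}}
\begin{proof}
Orbit closures are linear in period coordinates~\cite{EMM}. The four loci have dimension five, and the projection $H^1(X,\Sigma;\C)^-\to H^1(X,\C)^-$ has a one-dimensional kernel. So an orbit closure $\Nc$ of rank two which is not a component has dimension four, and the absolute periods are local coordinates on it. This applies in particular to $\Ac$, because orbit closures of rank one have dimension at most three.

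We claim that Veech surfaces with trace field $K=\Q(\sqrt2)$ are dense in $\Nc$. The argument is that of~\cite{Mc1} and~\cite[Th.~1.7]{EFW}. Consider the pairs $(u,v)$ in $H^1(X,K)^-$ of positive area which span a plane orthogonal to its Galois conjugate. Such pairs exist, and they are permuted by the rational symplectic similitudes with positive multiplier. Hence they are dense among all real pairs of positive area. The corresponding surfaces of $\Nc$ are Prym eigenforms, so their orbit closures have rank one~\cite{Mc2}. As the absolute periods are local coordinates on $\Nc$, these orbit closures have dimension two. The claim follows.

The decagon has trace field $\Q(\sqrt5)$. By Proposition~\ref{prop:summary}, $\Nc$ is therefore contained either in $\Tc$ or in the closed locus of unramified double covers of Prym forms in $\Hc(4)$. In the first case, Lemma~\ref{lm:irred} and $\dim\Nc=4$ give $\Nc=\Tc$. Taking $\Nc=\Ac$, we obtain $\Ac=\Tc$.
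\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\begin{proof}
By Proposition~\ref{prop:summary} and the equality $\Ac=\Tc$, only the covers of $\Qc(2,1,1)$ remain. A differential in this stratum can be written as $(x-x_0)(x-x_1)dx^2/y^2$ on a curve $y^2=(x-x_0)P(x)$, with $\deg P=5$. Its square root is the pull-back of the form $(x-x_1)dx/w$ on the curve $w^2=(x-x_1)P(x)$. So $(X,\omega)$ is a double cover of a surface in $\Hc(2)$, branched at the two points over $x_0$. These are not Weierstrass points.

If $(X,\omega)$ were a non-arithmetic Veech surface, so would be the surface in $\Hc(2)$, and the branch points would have finite orbits under its affine group~\cite{GJ}. But on a non-arithmetic Veech surface in $\Hc(2)$, only the Weierstrass points have finite orbits~\cite{Mo2}. Hence this stratum contributes nothing.
\end{proof}

\appendix

\section{The exceptional cusp of Model IV}\label{sec:except}

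We complete the proof of Proposition~\ref{prop:kappa}. By the proof of Lemma~\ref{lm:limit}, the remaining case is Model IV with $r^2=3/2$ and $y=-r/3$.

\begin{Lemma}
In this case, along $q=q(t)$ we have $I_2=\lambda q_1+O(q_1^2)$ with $\lambda\neq0$.
\end{Lemma}

\begin{proof}
Here $N(r)=-3/2$, so~\eqref{eq:flux} reads $2\mu_1+4\mu_2-3\mu_3=0$. Thus $\mu_3=2\mu_1$, and $|q_3|=|q_1|^2=|q_2|^2$. We also have
$$
U=s^2+rs+\tfrac14,\qquad (s+\alpha)(s+\beta)=s^2+\tfrac{2r}3s-\tfrac1{12}.
$$
Write $\tilde\omega=k\,ds/\big(f_0\cdot(s+\alpha)(s+\beta)\big)$. Then $\theta_0=(g/k)\,\tilde\omega$, where
$$
g=f_0'\cdot(s+\alpha)(s+\beta)=3s^4+4rs^3+2s^2-\tfrac1{48},\qquad g'=12sU+s.
$$
For the family $\theta_q$, the numbers in Lemma~\ref{lm:var} are $e(p)=g'(p)\Res_p\tilde\omega/k$. So $e(0)=0$, and $e(s_i)=s_i/k$ at the roots $s_1,s_2$ of $U$. In~\eqref{eq:var}, the coefficient of $q_2$ therefore vanishes, and the term in $q_3$ is $O(q_1^2)$. Since $s_1^*=\tau s_2$ and $s_2^*=\tau s_1$, we get
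$$
\frac1{f}=\frac{1+\lambda'q_1L+O(q_1^2)}{f_0},\qquad L=\frac{s_2}{s-s_1}+\frac{s_1}{s-s_2},\qquad \lambda'\neq0,
$$
uniformly on a fixed circle around $0$.

The form $\omega/f_0$ has a double pole at $0$ with zero residue. Hence $I_2=\lambda q_1+O(q_1^2)$, where $\lambda$ is a non-zero multiple of
$$
L'(0)=-\frac{s_1^3+s_2^3}{(s_1s_2)^2}=16\Big(r^3-\frac{3r}{4}\Big)=12r\neq0. \qedhere
$$
\end{proof}

\end{document}
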